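\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exem}[theo]{Example}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathbb H}\newcommand{\DD}{\mathbb D}\newcommand{\GG}{\mathbb G}
\newcommand{\kg}{\mathfrak g}\newcommand{\kh}{\mathfrak h}\newcommand{\kq}{\mathfrak q}
\newcommand{\ka}{\mathfrak a}\newcommand{\km}{\mathfrak m}
\newcommand{\CA}{\mathcal A}\newcommand{\CaD}{\mathcal D}\newcommand{\CE}{\mathcal E}
\newcommand{\CN}{\mathcal N}\newcommand{\CO}{\mathcal O}\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}\newcommand{\CT}{\mathcal T}\newcommand{\CZ}{\mathcal Z}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Pf}{Pf}
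\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\ad}{ad}

\title{The number of invariant eigendistributions of a real symmetric pair}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the invariant eigendistributions of every classical real
symmetric space $G/H$, on the tangent space and near the base point.
For every infinitesimal character, however singular, they form a space
of dimension $\sum_\ka[W(\ka):W_H(\ka)]$, where $\ka$ runs over the
classes of Cartan subspaces. On the tangent space there is a basis
which is entire in the character. The pair need not be nice. The
result also holds for the exceptional pairs outside five complex types,
and fails for a real form of one of these. The algebraic core of the
proof is a restriction theorem for the commuting scheme of two
commuting involutions.
\end{abstract}
\maketitle

\section*{Introduction}

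Let $G/H$ be a real reductive symmetric space and $\kq$ its tangent
space at the base point. The characters of $G/H$ are $H$-invariant
distributions on which the algebra $\DD(G/H)$ of invariant differential
operators acts by scalars. Their analogues on $\kq$ solve a holonomic
system introduced by Sekiguchi \cite{SEKI}. Laurent \cite{LAU} proved
that this system is always regular, so that its hyperfunction solutions
are distributions. It remains to find how many solutions there are.

For a real Lie algebra the answer is classical (see \cite{ROS}). It
depends on Harish-Chandra's theorem that the solutions are locally
integrable. That theorem fails for symmetric spaces, where a solution
may be supported by the singular set. The solutions have been computed
in rank one, notably by Faraut \cite{FAR} and van Dijk \cite{VD}. In
rank two, Harinck and Jacquet \cite{HJ,HAR} treated
$GL_4(\R)/GL_2(\R)\times GL_2(\R)$ with a regular character. Bellamy,
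Levasseur, Nevins and Stafford \cite{BLNS,BNS} determined the algebraic
structure of the system for the pairs they call robust. These include
Sekiguchi's nice pairs, but exclude most Grassmannians.

We prove here that for all robust pairs and all classical pairs, and
for \emph{every} infinitesimal character, the solutions form a space of
dimension
$$N=\sum_{\ka}\,[W(\ka):W_H(\ka)].$$
The sum is over the $H$-conjugacy classes of Cartan subspaces, and
$W(\ka)$, $W_H(\ka)$ are the complex and real Weyl groups. The formula
holds on $\kq$, and on $G/H$ near the base point. On $\kq$ the
solutions form a trivial holomorphic vector bundle over the space of
characters. In particular each of them is a limit of solutions with
regular character. For $GL_{r+n}(\R)/GL_r(\R)\times GL_n(\R)$ with
$n\ge r$, one finds $N=2,6,20,76,\dots$ for $r=1,2,3,4,\dots$

The precise statement is theorem \ref{thm:main}. For the classical
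pairs which are not robust, $H$ is the full group of fixed points in a
classical matrix group. We do not treat the complex types EIII, EVI,
EVII, EIX and FII. Neither restriction can simply be dropped, as
examples \ref{ex:1} and \ref{ex:2} show.

The first section contains the analysis. We show that formal solutions
of an Euler equation converge. We then give conditions under which a
Hermite series, with no growth assumed, is a tempered distribution.
This is where Laurent's theorem will be used.

The second section deals with symmetric pairs. We reduce the theorem to
the freeness of the module of coinvariants of the Hermite functions.
For robust pairs, freeness follows from \cite{BLNS}. For the other
classical pairs we deduce it from theorem \ref{thm:chev}, which says
that the quotient of a certain commuting scheme is reduced and
Cohen--Macaulay.

The underlying commuting variety was introduced by Panyushev
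\cite{PAN}. Filtering Hermite functions by degree is a device of Howe
\cite{HOWE}, and Li, Xiao and Yu \cite{LXY} recently used it to prove
symmetries of invariant distributions of complex pairs. Determinants
and Pfaffians are the main tool in the restriction theorems of
Chen--Ng\^o \cite{CN}, Song--Xia--Xu \cite{SXX} and
Nadimpalli--Pattanayak \cite{NP}. The case of complex groups in theorem
\ref{thm:chev} overlaps with \cite{NP}.

\section{Homogeneous solutions and Hermite series}

In this section $V$ is a Euclidean space of dimension $n$, and
$E=\sum x_i\partial_i$ is its Euler vector field.

\subsection{Euler equations}\label{sec:euler}

A distribution is said to be \emph{of degree} $a\in\C$ if a power of
$E-a$ kills it. Such a distribution on a star-shaped neighborhood of
$0$ extends uniquely to one on $V$, which is tempered. A \emph{formal
series} is a sum $\sum T_a$ with $T_a$ of degree $a$, where $a$ runs
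over $S+\N$ for some finite set $S$. Differential operators with
coefficients holomorphic at $0$ act on formal series.

Let $\Omega_\C$ be a balanced open neighborhood of $0$ in $V_\C$, and
$\Omega=\Omega_\C\cap V$. Let $\CA(\Omega)$ be the span of the products
$fv$, with $f$ holomorphic on $\Omega_\C$ and $v$ of some degree.
Expanding each $f$ in homogeneous polynomials, we write
$T\in\CA(\Omega)$ as a convergent series $\sum T_a$. The $T_a$ depend
only on $T$, since they are determined by the expansion of $T(sx)$ in
the functions $s^a\log^js$. So $\CA(\Omega)$ embeds in the space of
formal series, compatibly with differential operators and with linear
automorphisms preserving $\Omega_\C$.

\begin{lemm}\label{lem:euler}
Let $P=E^m+\sum_{j<m}a_jE^j$ with $a_j$ holomorphic on $\Omega_\C$.
Every distribution on $\Omega$ killed by $P$ belongs to $\CA(\Omega)$.
So does every formal series killed by $P$.
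\end{lemm}

\begin{proof}
Write the equation as a system $Eu=Au$, and let $A=\sum A_j$ be the
homogeneous expansion. We use the classical normal form of a Fuchsian
system. We look for $Y=1+\sum_{j>0}Y_j$ and $A'=A_0+\sum_{j>0}A'_j$
such that $EY=AY-YA'$, that is
$$(j-\ad A_0)Y_j=\sum_{0<i\le j}(A_iY_{j-i}-Y_{j-i}A'_i).$$
This is solved recursively with $A'_j$ in the generalized kernel of
$j-\ad A_0$. Thus $A'$ is a polynomial.

Take sup norms on a compact subset of $\Omega_\C$. For some $\rho>1$
the series $\sum\rho^i(\|A_i\|+\|A'_i\|)$ converges. Since
$\|(j-\ad A_0)^{-1}\|=O(1/j)$, the sequence $\rho^j\|Y_j\|$ is bounded.
So $Y$ is holomorphic on $\Omega_\C$. It is invertible, because
$E\det Y=\tr(A-A')\det Y$ and $\det Y(0)=1$.

Now $v=Y^{-1}u$ satisfies $Ev=A'v$. Its component $v^a$ in the
generalized $a$-eigenspace of $A_0$ satisfies
$(E-A_0)v^a=\sum_{j>0}A'_jv^{a-j}$. By induction $v^a$ is of degree
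$a$. This applies both to distributions and to formal series.
\end{proof}

\subsection{Growth of Hermite series}

Let $\gamma=e^{-|x|^2/2}$ and $\CP=\C[V]\gamma=\bigoplus_m\CP_m$, where
$\CP_m$ is spanned by the Hermite functions of level $m$. An element of
the algebraic dual $\CP^*$ is a series $\Phi=\sum\Phi_m$ with
$\Phi_m\in\CP_m$. Tempered distributions embed in $\CP^*$, and the ring
$\CaD(V)$ of polynomial differential operators acts on $\CP^*$.

Write $P\in\CaD(V)$ in terms of $z_j=(x_j-\partial_j)/\sqrt2$ and
$\zeta_j=(x_j+\partial_j)/\sqrt2$. We denote by $\sigma_P(z,\zeta)$ its
part of highest total degree.

\begin{prop}\label{prop:growth}
Let $\Phi\in\CP^*$ be killed by finitely many operators $P_i$ and
$Q_j$, where the $Q_j$ preserve each $\CP_m$. Assume that for each
$t\in\C$ with $|t|<1$, the equations
$$\sigma_{P_i}(tw,\bar w)=0,\qquad\sigma_{Q_j}(w,\bar w)=0$$
have no nonzero solution $w\in V_\C$. Then
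$\|\Phi_m\|_{L^2}=O(e^{\ep m})$ for every $\ep>0$.
\end{prop}

\begin{proof}
Let $\mathbf m$ act on $\CP_m$ by $m$, and let $\Sigma$ be the unit
sphere of $V_\C$. The operators $z_j(\mathbf m+1)^{-1/2}$ generate the
Toeplitz $C^*$-algebra. Its quotient by the compact operators is
$C(\Sigma)$, the generators having symbols $w_j$
\cite[Theorem 5.7]{ARV}. Say that an operator has weight $j$ if it maps
each $\CP_m$ to $\CP_{m+j}$. Its symbol then satisfies
$f(e^{i\phi}w)=e^{ij\phi}f(w)$. By averaging, every continuous function
with this property is the symbol of an operator of weight $j$.

Multiply each given operator, of degree $d$ say, on the left by
$(\mathbf m+1)^{-d/2}$. We obtain Toeplitz operators $G_i$ which kill
$\Phi$. Put $k_i=d$ for the operators $P$ and $k_i=0$ for the operators
$Q$. Then $G_i$ is a finite sum $\sum_{j\ge0}G_i^{(j)}$ with
$G_i^{(j)}$ of weight $j-k_i$. The symbol $g_i(w,\tau)$ of
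$\sum\tau^jG_i^{(j)}$ is $\sigma_P(\tau^2w,\bar w)$ or
$\sigma_Q(w,\bar w)$. So the $g_i$ have no common zero with $|\tau|<1$.

Fix $0<\tau_1<\tau_0<1$ and $\eta>0$. There are functions
$h_i(w,\tau)$, continuous in $w$ and polynomial in $\tau$, such that
$$\Bigl|1-\sum h_ig_i\Bigr|\le\eta\qquad(w\in\Sigma,\ |\tau|\le\tau_0).$$
For fixed $w$ this follows from B\'ezout's identity, and one then uses
a partition of unity. Averaging over
$(w,\tau)\mapsto(e^{i\phi}w,e^{-i\phi}\tau)$, we may assume that the
coefficient of $\tau^j$ in $h_i$ has weight $j+k_i$. Lift these
coefficients to operators of the same weights, and let $H_i$ be their
sum.

The operator $S=1-\sum H_iG_i$ fixes $\Phi$. It is a finite sum of
operators of weights $j\ge0$. By Cauchy's inequalities their essential
norms are at most $\eta\tau_0^{-j}$. Hence $b_m=\tau_1^m\|\Phi_m\|$
satisfies, for large $m$,
$$b_m\le2\eta\sum_{j\ge0}(\tau_1/\tau_0)^j\,b_{m-j}.$$
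If $\eta$ is small, $(b_m)$ is therefore bounded. Finally, $\tau_1<1$
was arbitrary.
\end{proof}

\subsection{Hermite series and regularity}

We use two known facts. Hyperfunction solutions of a regular holonomic
system are distributions \cite[\S8]{KAS}. A series of spherical
harmonics whose $m$-th term has norm $O(e^{\ep m})$ for all $\ep>0$ is
a hyperfunction on the sphere; this is dual to \cite{SEE}.

\begin{prop}\label{prop:tempered}
Consider a regular holonomic system on $V_\C$ defined by homogeneous
operators of $\CaD(V)$. Let $L\subset\CP^*$ be a finite dimensional
$E$-stable space of solutions. If its elements satisfy the conclusion
of proposition \ref{prop:growth}, they are tempered distributions.
\end{prop}

\begin{proof}
Let $\Phi$ be the column formed by a basis of $L$, so that
$E\Phi=A\Phi$ for a constant matrix $A$. If $f$ is a homogeneous
polynomial of degree $m$, this gives
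$\Phi(|x|^2f\gamma)=(A+m+n)\Phi(f\gamma)$. For large $m$ the matrix
$$c_m=\int_0^\infty\rho^{A+m+n-1}e^{-\rho^2/2}d\rho
=2^{(A+m+n)/2-1}\,\Gamma\bigl((A+m+n)/2\bigr)$$
is invertible, and $c_{m+2}=(A+m+n)c_m$. So the formula
$\varphi(f|_S)=c_m^{-1}\Phi(f\gamma)$, for $m$ large, defines a
functional $\varphi$ on the polynomial functions on the unit sphere $S$
of $V$.

If $f$ is harmonic, then $f\gamma\in\CP_m$ and
$\|f\gamma\|^2=\frac12\Gamma(m+\frac n2)\|f\|^2_{L^2(S)}$. By
Stirling's formula, $\|c_m^{-1}\|\,\Gamma(m+\frac n2)^{1/2}$ has
polynomial growth. Hence $\varphi$ is a hyperfunction. Put
$T=|x|^A\varphi(x/|x|)$ on $V-\{0\}$.

Let $P\in\CaD(V)$ be homogeneous of degree $d$, and write
$PT=|x|^{A+d}\psi(x/|x|)$. For $f$ of large degree $m$ we have
$(P\Phi)(f\gamma)=c_{m+d}\,\psi(f|_S)$. Indeed both sides involve only
finitely many harmonics of $\varphi$, and for smooth $\varphi$ this is
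an integration by parts. So $T$ solves the system, and $\varphi$ is a
distribution.

Then $T$ has a tempered extension to $V$. It agrees with $\Phi$ on the
functions $f\gamma$ with $f$ of large degree. The difference is thus a
combination of derivatives of $\delta_0$.
\end{proof}

\section{Real symmetric pairs}

\subsection{Definitions}

Let $G$ be an open subgroup of the real points of a reductive algebraic
matrix group, stable under $\theta(g)={}^tg^{-1}$. Let $\sigma$ be an
algebraic involution of $G$ commuting with $\theta$, let $H$ be an open
subgroup of $G^\sigma$, and put $K=H^\theta$. We write $H_\C$, $K_\C$
for the Zariski closures. We have $\kg=\kh\oplus\kq$, and
$\kh=\kh^+\oplus\kh^-$ under $\theta$. We may assume that $\sigma$
preserves the trace form $\kappa$. The space $\kq$ is Euclidean for
$-\kappa(u,\theta v)$, and $w^*=-\theta\bar w$ is the adjoint of
$w\in\kg_\C$.

We assume that $I=\C[\kq]^H$ is a polynomial ring $\C[p_1,\dots,p_r]$
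with homogeneous generators, as it is when $G$ is connected and for the
pairs listed below. Put $\km=(p_1,\dots,p_r)$. Through $\kappa$, each
$p\in I$ defines an operator $p(\partial)$ with constant coefficients.
This is the action of $I$ on functions and distributions which we use.

A Cartan subspace is a maximal abelian subspace $\ka\subset\kq$ made of
semisimple elements. Let $W_H(\ka)\subset W(\ka)$ be the groups induced
on $\ka_\C$ by its normalizers in $H$ and in $H_\C$. We put
$$N=\sum_\ka\,[W(\ka):W_H(\ka)],$$
summing over the $H$-conjugacy classes. These classes correspond
bijectively to the $K$-conjugacy classes of $\theta$-stable Cartan
subspaces, and for such a subspace $W_H(\ka)$ is realized in $K$
\cite{OM}.

Let $m_\alpha$ be the multiplicities of the restricted roots of the
complexified pair. The pair is \emph{robust} \cite{BLNS} if, in each
irreducible factor, the numbers $m_\alpha+m_{2\alpha}$ ($\alpha$
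indivisible) are all at most $2$ or all even. The first condition is
Sekiguchi's niceness. An irreducible complex pair which is not robust
is of type AIII, BDI, CII, DIII, EIII, EVI, EVII, EIX or FII. By
Berger's classification \cite{BER}, every irreducible classical real
pair of Lie algebras which is not robust comes from the following
table. The first and last columns are explained in section
\ref{sec:class}.

$$\begin{array}{c|l|l|c}
\text{type}&G&H&\text{signs}\\ \hline
\mathrm c&GL_{m+n}(\C)&GL_m(\C)\times GL_n(\C)&\\
\mathrm c&O_{m+n}(\C)&O_m(\C)\times O_n(\C)&\\
\mathrm c&Sp_{2m+2n}(\C)&Sp_{2m}(\C)\times Sp_{2n}(\C)&\\
\mathrm c&O_{2n}(\C)&GL_n(\C)&\\
\mathrm{ss}&GL_{m+n}(\R)&GL_m(\R)\times GL_n(\R)&\\
\mathrm{ss}&Sp_{2m+2n}(\R)&Sp_{2m}(\R)\times Sp_{2n}(\R)&{+}{+}{-}\\
\mathrm{ss}&O(n,n)&GL_n(\R)&{-}{-}{+}\\
\mathrm{nn}&GL_{m+n}(\HH)&GL_m(\HH)\times GL_n(\HH)&\\
\mathrm{nn}&O^*_{2m+2n}&O^*_{2m}\times O^*_{2n}&{+}{+}{-}\\
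\mathrm{oo}&O^*_{4n}&GL_n(\HH)&{-}{-}{-}\\
\mathrm{os}&Sp_{4n}(\R)\quad[Sp(n,n)]&Sp_{2n}(\C)&{-}{+}{-}\\
\mathrm{ps}&O(2d_1,2d_2)\quad[O^*_{2d_1+2d_2}]&U(d_1,d_2)&{+}{-}{+}\\
\mathrm{pp}&U_{\mathbb F}(d_1+d_3,d_2+d_4)&
U_{\mathbb F}(d_1,d_2)\times U_{\mathbb F}(d_3,d_4)&{+}{+}{+}
\end{array}$$

Here $\mathbb F$ is $\R$, $\C$ or $\HH$. A group in brackets is
obtained by replacing $\kq$ with $i\kq$. It gives the same
representation of $H$ and needs no separate treatment.

\begin{defi}
The pair $(G,H)$ is \emph{standard} if the linear group induced by $H$
on $\kq$ is a product of factors, each coming from a robust pair or
from a pair of the table.
\end{defi}

\subsection{The dimension formula}

For $\delta>0$, let $\Omega_\delta$ be the set of $w\in\kq$ such that
$|p_i(w)|<\delta$ for all $i$. For small $\delta$, the exponential map
identifies it with an $H$-invariant neighborhood of the base point of
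$G/H$.

\begin{theo}\label{thm:main}
Let $(G,H)$ be a standard pair.
\begin{enumerate}
\item Let $F$ be an ideal of finite codimension of $I$. The
$H$-invariant hyperfunctions on $\kq$ killed by $F$ form a space of
dimension $N\dim I/F$.
\item There are distributions $T_1(\lambda),\dots,T_N(\lambda)$ on
$\kq$, entire in $\lambda\in\C^r$, which for every $\lambda$ form a
basis of the $H$-invariant solutions of $p_i(\partial)T=\lambda_iT$,
$1\le i\le r$.
\item Let $F$ be an ideal of finite codimension of $\DD(G/H)$. For all
small $\delta$, the $H$-invariant distributions on
$\exp(\Omega_\delta)H$ killed by $F$ form a space of dimension
$N\dim\DD(G/H)/F$.
\end{enumerate}
\end{theo}

Let $\CZ\subset\kq_\C$ be the scheme defined by the equations
$[w,\theta w]=0$, and put
$$B=\C[\CZ]^{K_\C},\qquad\CN=(\CP/\kh\CP)^K,$$
where $\CP=\C[\kq]\gamma$. Both are $I$-modules.

\begin{theo}\label{thm:chev}
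For the pairs of the table, $B$ is reduced, Cohen--Macaulay, and free
of rank $N$ over $I$. In particular, a $K$-invariant polynomial which
vanishes on the $\theta$-stable Cartan subspaces lies in the ideal
generated by the entries of $[w,\theta w]$.
\end{theo}

We first show, for an arbitrary pair, that $B$ and $\CN$ have rank $N$
(lemma \ref{lem:rank}). We then show that $\CN$ computes the solutions
with zero character (lemma \ref{lem:auto}). Next we prove that $\CN$ is
projective, for robust pairs in lemma \ref{lem:robust} and for the
table in section \ref{sec:class}. The other characters are reached by
perturbation in section \ref{sec:end}.

\subsection{Coinvariants of the Hermite functions}

Any two matrices satisfy
$$\bigl\|[u,u^*]+[v,v^*]\bigr\|^2
=\|[u,u^*]\|^2+\|[v,v^*]\|^2+2\|[u,v^*]\|^2-2\|[u,v]\|^2.$$
Hence
\begin{equation}\label{eq:normal}
[u,v]=[u,u^*]+[v,v^*]=0\quad\Longrightarrow\quad
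u,v,u^*,v^*\text{ commute}.
\end{equation}
Let $\CZ_0$ be the union of the spaces $\ka_\C$, for $\ka$ a
$\theta$-stable Cartan subspace. Every $\theta$-stable abelian subspace
of $\kq$ lies in such an $\ka$. So by \eqref{eq:normal}, $\CZ_0$ is
defined by the equations
\begin{equation}\label{eq:Z0}
[w,\theta w]=0,\qquad[w,w^*]+[\theta w,\theta w^*]=0.
\end{equation}
It is thus the set of minimal vectors of $K_\C$ in $\CZ$. By the
Kempf--Ness theorem, the closed $K_\C$-orbits in $\CZ$ correspond
bijectively to the $K$-orbits in $\CZ_0$. A semisimple element on which
$\km$ vanishes is zero. Hence $B/\km B$ is finite dimensional, and $B$
is finite over $I$.

\begin{lemm}\label{lem:rank}
The $I$-modules $B$ and $\CN$ are finite of rank $N$, and $B$ is
generically reduced over $I$. If $B$ is free, so is $\CN$.
\end{lemm}

\begin{proof}
A generic fiber of $(p_1,\dots,p_r)$ is smooth and is a single
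$H_\C$-orbit of regular semisimple elements. Let $w$ be a point of
$\CZ$ in this fiber. Then $w$ and $\theta w$ are regular elements of
one complex Cartan subspace. For $Z=Z^++Z^-\in\kh_\C$, the derivative
of $[w,\theta w]$ in the direction $[Z,w]$ is
$2\ad(w)\ad(\theta w)Z^-$. It vanishes only if $[Z^-,w]=0$. So the
fiber of $\CZ$ has the same tangent space at $w$ as $K_\C w$. It is
therefore reduced, and is a finite union of closed orbits. Counting the
$K$-orbits of its points in $\CZ_0$, we find $N$.

Filter $\CN$ by the degree of polynomials. For $Z\in\kh^-$, the top
term of $Z(f\gamma)$ is $\kappa(Z,[w,\theta w])f\gamma$ up to sign. The
top term of $p(\partial)(f\gamma)$ is $p(\theta w)f\gamma$. So
$\gr\CN$ is a quotient of $B$, with $I$ acting through the automorphism
$\theta$.

We show that the kernel of $B\to\gr\CN$ is nilpotent. Let $f$ be
$K$-invariant of degree $m$, with top term $f_m$, and assume
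$f\gamma\in\kh\CP$. Let $v$ be regular in a $\theta$-stable Cartan
subspace. The closed orbit $Hv$ carries a tempered invariant measure,
so
$$\int_{Hv}s^{-m}f(su)\,e^{-s^2|u|^2/2}\,du=0\qquad(s>0).$$
The norm attains its minimum on $Hv$ exactly on $Kv$ \cite{RS}. Divide
by the integral of $e^{-s^2|u|^2/2}$ and let $s\to\infty$. We get
$f_m(v)=0$. So $f_m$ vanishes on $\CZ_0$, and is nilpotent in $B$.

The kernel is thus a torsion $I$-module. Hence $\gr\CN$ and $\CN$ have
rank $N$. If $B$ is free, the kernel is zero, and a homogeneous basis
of $B$ lifts to a basis of $\CN$.
\end{proof}

Let $\CE$ be the span of the $H$-invariant distributions on $\kq$ which
are of some degree and are killed by a power of $\km$. It is stable
under $\CaD(\kq)^H$, on which $\ad\km$ acts locally nilpotently.

\begin{lemm}\label{lem:auto}
Restriction to $\CP$ identifies $\CE$ with
$\bigcup_k(\CN/\km^k\CN)^*$.
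\end{lemm}

\begin{proof}
The elements of $\CE$ are tempered, so restriction is injective. The
space $L=(\CN/\km^k\CN)^*$ consists of the $K$-invariant elements of
$\CP^*$ killed by $\kh$ and by $\km^k$. It is finite dimensional and
$E$-stable. It is enough to show that its elements are tempered.

We apply proposition \ref{prop:growth}. We take for the $Q_j$ a basis
of $\kh^+$, and for the $P_i$ a basis of $\kh^-$ together with the
$p_i(\partial)^k$. Up to constants, the symbols are
$$\kappa\bigl(Z^+,[z,\theta\zeta]+[\theta z,\zeta]\bigr),\qquad
\kappa\bigl(Z^-,[\zeta,\theta\zeta]-[z,\theta z]\bigr),\qquad
p_i(\theta\zeta-\theta z)^k.$$
Let $w$ solve the equations of that proposition, with $|t|<1$. The
second family gives $\overline{[w,\theta w]}=t^2[w,\theta w]$, hence
$[w,\theta w]=0$. The first family gives the other equation of
\eqref{eq:Z0}. So $w$ and $\bar w$ lie in one space $\ka_\C$, and
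$\bar w-tw$ is semisimple. The third family shows that $\bar w=tw$.
Therefore $w=0$.

The system defined by $\kh_\C$ and an ideal of finite codimension of
$I$ is regular holonomic by \cite[Theorem 2.2.1]{LAU}. We conclude by
proposition \ref{prop:tempered}.
\end{proof}

\begin{lemm}\label{lem:robust}
If the pair is robust, $\CN$ is a projective $I$-module.
\end{lemm}

\begin{proof}
Let $H^0$ be the identity component of $H$. The module $\CN$ is a
direct summand of the module attached to $H^0$, and $\C[\kq]^{H^0}$ is
free over $I$. So we may assume that $H$ is connected. Then
$\CN=\CP/\kh\CP$ is a module over
$A=\CaD(\kq)^H/(\CaD(\kq)\kh)^H$, because
$(\kh\CaD(\kq))^H=(\CaD(\kq)\kh)^H$. For a robust pair, the main
results of \cite{BLNS} say that the radial part map has kernel
$(\CaD(\kq)\kh)^H$ and that its image is a simple ring. So $A$ is
simple, and it contains $I$.

Suppose that $\mathfrak P$ is minimal among the primes of $I$ at which
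$\CN$ is not free. The depth $j$ of $\CN_{\mathfrak P}$ is less than
the height of $\mathfrak P$. By local duality, the local cohomology
$H^j_{\mathfrak P}(\CN_{\mathfrak P})$ is nonzero and of finite length.
Since $\ad I$ is locally nilpotent on $A$, the multiplicative subsets
of $I$ are Ore sets. So the \v Cech complex makes this group an
$A$-module. It is killed by a power of $\mathfrak P\ne0$, which
contradicts the simplicity of $A$.
\end{proof}

\subsection{The classical pairs}\label{sec:class}

We now take a pair of the table. Let $M$ be the defining representation
of the complex classical group, and let $\dagger$ be the adjoint for
its bilinear form, if there is one. The involution $\sigma$ is
conjugation by an operator $s$ with $s^2=1$. We put $\pi_\pm=(1\pm s)/2$.

In type c, $\CZ$ is the scheme of commuting pairs $(x,y)$ in the
complex space $\kq$, and $K_\C=H$. In the other types we write $w=x+y$
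with $\theta x=x$ and $\theta y=-y$. The equation of $\CZ$ is again
$xy=yx$.

In the rows with signs $\ep_0\ep_1\ep_2$, the involution $\theta$ is
conjugation by an operator $t$, with
$$t^2=1,\qquad st=\ep_0ts,\qquad s^\dagger=\ep_1s,\qquad
t^\dagger=\ep_2t.$$
The last two relations are absent when $\mathbb F=\C$. Let $t'$ be a
multiple of $st$ with $t'^2=1$. Then $t$ commutes with $x$ and
anticommutes with $y$, while $t'$ does the opposite. For $GL(\R)$ and
$GL(\HH)$ there is no $t$. There $\theta$ defines a bilinear form on
$M$, for which $x$ is skew while $y$ and $s$ are self-adjoint.

\subsubsection*{Traces}
The group $K_\C$ is the centralizer of $s$, and of $t$ if present, in a
general linear, orthogonal or symplectic group. The orbit of $(s,t)$
under that group is closed. The first fundamental theorem \cite{PRO}
thus shows that $B$ is generated by traces of words in $s,t,x,y$.

In type c these reduce to $\tr(x^iy^j)$ with $i+j$ even. In the other
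types, commutation and cyclicity of the trace leave only
$$\tr(x^{2i}y^{2j}),\qquad\tr(tx^i),\qquad\tr(t'y^j).$$
Conjugation by $s$ and taking adjoints show that $\tr(tx^i)=0$ unless
$(-1)^i=\ep_0=\ep_2$. The same holds for $t'$, with $\ep_0\ep_1\ep_2$
in place of $\ep_2$. The first letter of the type records the outcome
for $x$, and the second for $y$. The even exponents remain for the
letter p, the odd ones for o, and none for s or n. Let $\CT$ be the
vector space with basis the remaining symbols of positive degree, and
$\widehat\CT$ its completion. They depend only on the row of the table.

\subsubsection*{Blocks}
The small members of each row give points of $\CZ$ depending on
parameters $\xi,\eta$. We call them blocks, and put $a=\xi^2$,
$b=\eta^2$.

In type c there is one block. It is $x=\xi v$, $y=\eta v$ with $v^2=1$,
in the smallest pair of rank one.

In the other types, an \emph{$x$-block} has rank one, with $y=0$ and
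$x^2=a$. There are two of them for the letter p, with $t=1$ and $t=-1$.
There is one for o, with $tx=\xi$, one for s, and none for n. The
\emph{$y$-blocks} are described in the same way with $t'$. There is
also a \emph{double block} of rank two, with $x^2=a$ and $y^2=b$. It is
obtained from the smallest complex pair of rank one by restriction of
scalars. Its dimension is twice that of the other blocks, and
$\tr(tx^i)$ and $\tr(t'y^j)$ vanish on it.

Each pair and each block has a \emph{size}:
$$\begin{array}{c|c|c|c|c}
\text{type}&\text{size }d&x\text{-blocks}&y\text{-blocks}&\text{double}\\ \hline
\mathrm{pp}&(d_1,d_2,d_3,d_4)&1010,\ 0101&1001,\ 0110&1111\\
\mathrm{ps}&(d_1,d_2)&20,\ 02&11&22\\
\text{others}&r&1&1&2
\end{array}$$
The block of type c has size $1$. A direct sum of blocks of total size
at most $d$, completed by zero, is a point of $\CZ$.

Let $\GG$ be the following group of tuples of power series with
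constant term $1$. In type c it consists of the even series
$P(\xi,\eta)$. Otherwise a tuple consists of a series $D(a,b)$ and of
one series for each block of rank one. They are subject to the relation
\begin{equation}\label{eq:axis}
D(a,0)=P(a)^2\ \ (\mathrm s),\qquad
D(a,0)=P(\xi)P(-\xi)\ \ (\mathrm o),\qquad
D(a,0)=P(a)P'(a)\ \ (\mathrm p)
\end{equation}
for the $x$-blocks, and to the analogous relation for $D(0,b)$. The
letter n imposes nothing.

As \emph{coordinates} on $\GG$ we take the nonconstant coefficients of
the series of rank one, and the \emph{mixed} coefficients of $D$, that
is those of $a^ib^j$ with $i,j>0$. They are independent. Each is given
the size of its block.

Evaluating $\exp\tau$ on the blocks is a bijection from $\widehat\CT$
to $\GG$, as one sees by taking logarithms in \eqref{eq:axis}. If
$g\in\GG$ corresponds to $\tau$, let $\chi(g)$ be the image of
$\exp\tau$ in the completion of $B$. For $\beta$ in the graded dual
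$B^\vee$, the function $F_\beta(g)=\beta(\chi(g))$ is a polynomial in
the coordinates. The map $\beta\mapsto F_\beta$ is injective, since
$\CT$ generates $B$.

\begin{lemm}\label{lem:size}
The image of $B^\vee$ is the span of the monomials of size at most $d$.
\end{lemm}

\begin{proof}
On a sum of blocks, $\chi(g)$ is the product of the corresponding
series, in separate variables. Taking Taylor coefficients, we obtain
all the monomials of size at most $d$.

For the converse, fix a component $d_i$ of $d$. Write $e_i$ for the
same component of the size of a block $e$. We shall take for $\Delta$
the determinant or Pfaffian of a matrix in $s,t,x,y$. It will depend
polynomially on a number $\ep$ and on auxiliary parameters, and be
equal to $\ep^{d_i}$ at $x=y=0$. By the identity $\log\det=\tr\log$,
the logarithm of $\ep^{-d_i}\Delta$ comes from an element of
$\widehat\CT$ independent of $d$. So if $\Delta_e$ is the value of
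$\Delta$ on the block $e$, then
\begin{equation}\label{eq:delta}
\beta(\Delta)=\ep^{d_i}F_\beta\bigl((\ep^{-e_i}\Delta_e)_e\bigr).
\end{equation}
The left side is polynomial in $\ep$. Suppose that the part of
$F_\beta$ of highest $i$-th size has size greater than $d_i$. Then this
part vanishes on the coordinates of $(\Delta_e)|_{\ep=0}$. This is
impossible if any finite set of these coordinates takes generic values
as the parameters vary. It remains to give such a $\Delta$ in each
type.

Pfaffians of self-adjoint operators on a symplectic space are
normalized by $\Pf(1)=1$. Below, $u_j$ and $f_j$ are arbitrary
polynomials in two variables, evaluated at $(x^2,y^2)$.

\emph{Type} c. In the first three rows, let $U$ be the smaller
eigenspace of $s$. Take for $\Delta$ the determinant of $u(x,y)$ on
$U$, or its Pfaffian in the symplectic case, where $u$ is even and
$u(0)=\ep$. The value on the block is $u$, which is arbitrary.

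For $O_{2n}(\C)$, give the pair size $n$ and the block size $2$; this
does not change the statement. Take
$$\Delta=\Pf\bigl(\ep s+\pi_+f(x,y)+\pi_-g(x,y)\bigr)/\Pf(s)$$
with $f$ and $g$ odd. The value on the block is $\ep^2+fg$. An even
series without constant term and with nondegenerate quadratic part is a
product of two odd series, which one finds degree by degree. This gives
the required genericity.

\emph{Type} ss. By type c, the expression $u(0)^r\chi(u/u(0))$ is
polynomial in $u$, in each degree, on the scheme of all commuting pairs
of $\kq_\C$. Take for $\Delta$ its restriction to $\CZ$, with
$u=u_0+xy\,u_3$ and $u_0(0)=\ep$. Formula \eqref{eq:delta} holds. The
values on the blocks are $u_0(a,0)$, $u_0(0,b)$ and
$D=u_0^2-ab\,u_3^2$. The first two are arbitrary, and $u_3^2$ is an
arbitrary unit up to any given order.

\emph{Type} nn. Let $u_0(0)=\ep^2$, and let $U$ be as above. For
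$GL(\HH)$ take the Pfaffian of $u_0$ on $U$. For $O^*$ take its
determinant on $U\cap\ker(t-1)$. In both cases $D=u_0$.

\emph{Type} os. Take the Pfaffian of $u_0+tx\,u_1+xy\,u_3$ on
$\ker(s-1)$, with $u_0(0)=\ep$. The self-adjoint operators $tx$ and
$xy$ anticommute. So the values are
$$u_0(a,0)+\xi u_1(a,0),\qquad u_0(0,b),\qquad
D=u_0^2-a\,u_1^2-ab\,u_3^2,$$
and we conclude as in type ss.

\emph{Type} oo. The space $\ker(s-1)$ is symplectic for the form
$(tv,v')$. The operators $tx$ and $t'y$ are self-adjoint on it and
anticommute. Take the Pfaffian of $u_0+tx\,u_1+t'y\,u_2$, with
$u_0(0)=\ep$. The values are
$$u_0(a,0)+\xi u_1(a,0),\qquad u_0(0,b)+\eta u_2(0,b),\qquad
D=u_0^2-a\,u_1^2-b\,u_2^2.$$
The first two are arbitrary. If $u_1(0)\ne0$, adding a multiple of $b$
to $u_1$ changes the mixed part of $D$ arbitrarily and nothing else.

\emph{Type} pp. By symmetry let $i=1$. Put $\pi_1=(1+t)/2$ and
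$\pi_2=(1-t)/2$. Take the determinant of $\pi_1u_1+\pi_2u_2+xy\,u_3$ on
$\ker(s-1)$, or its Pfaffian if $\mathbb F=\HH$, with $u_1(0)=\ep$ and
$u_2(0)=1$. The values are the restrictions of $u_1$ and $u_2$ to the
two axes, and $D=u_1u_2-ab\,u_3^2$. We conclude as in type ss.

\emph{Type} ps. Again let $i=1$. Take
$$\Delta=\Pf\bigl(s(\ep\pi_1+\pi_2)+\pi_+(\pi_1xf_1+\pi_2xf_2+yf_3)
+\pi_-(x+y)\bigr)/\Pf(s).$$
The values on the blocks of rank one are
$$P=\ep^2+af_1(a,0),\qquad P'=1+af_2(a,0),\qquad\ep+bf_3(0,b).$$
On the double block, $\pi_+\pi_1x$ has rank two. Hence $D=D_0+f_1D_1$
with $D_0$ and $D_1$ independent of $f_1$. The polynomial $D_1$
vanishes for $a=0$. By \eqref{eq:axis} it equals $aP'$ for $b=0$. So it
is $a$ times a unit. Adding a multiple of $b$ to $f_1$ therefore
changes the mixed part of $D$ arbitrarily and nothing else.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:chev}]
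It is enough to prove that $B$ is Cohen--Macaulay of dimension $r$. It
is then free over $I$, and lemma \ref{lem:rank} shows that it is
reduced and of rank $N$.

Put $R=\C[a,b]$. In types c and nn, lemma \ref{lem:size} identifies $B$
with the ring of symmetric tensors $S^r(\C[\xi,\eta]^{\rm even})$ or
$S^{r/2}R$. These are rings of invariants of finite groups, hence
Cohen--Macaulay.

In the other types, let $\psi_k$ be the multiple of $\tr(x+y)^{2k}$
whose values on the blocks are $a^k$, $b^k$ and
$(\xi+\eta)^{2k}+(\xi-\eta)^{2k}$. Let $\Lambda_k$ be the polynomial
ring on the symbols $\psi_1,\dots,\psi_k$. We show that $B$ is finite
and free over $\Lambda_r$.

We use the following remark. Let $M_j$ be graded modules of functions
on blocks of rank $k_j\in\{1,2\}$, finite and free over
$\Lambda_{k_j}$. For example $R$, $aR$ and $abR$ are free over
$\Lambda_2=\C[a+b,(a-b)^2]$. Let each $\psi_k$ act on a tensor product
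as the sum of its actions on the factors. If $\sum n_jk_j=r$, then
\begin{equation}\label{eq:free}
\textstyle\bigotimes_jS^{n_j}M_j\quad\text{is finite and free over }\Lambda_r.
\end{equation}
Indeed it is a graded summand of $\bigotimes M_j^{\otimes n_j}$, which
is free over a ring of partially symmetric polynomials in $r$
variables.

Adjoin to the coordinates one variable $z_i$ for each component of the
size, and call $\CR$ the resulting polynomial ring. Give the series of
a block of size $e$ the constant term $z^e$. By lemma \ref{lem:size},
$B^\vee$ is the component $\CR_d$ of size exactly $d$. The transpose of
$\psi_k$ is the derivation of $\CR$ which kills the $z_i$ and
multiplies each series by the value of $\psi_k$ on its block. We shall
filter $\CR_d$ so that the duals of the quotients are of the form
\eqref{eq:free}.

\emph{Types} ss, os \emph{and} oo. The two series of rank one have the
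same constant term. Their coefficients thus form the dual of the ring
$A$ of functions on two lines glued at their origins, and $A$ is free
over $\Lambda_1$. Filter $\CR_r$ by the degree in the mixed
coefficients. The other coefficients of $D$ have degree zero by
\eqref{eq:axis}. So the duals of the quotients are
$S^{r-2j}A\otimes S^j(abR)$.

\emph{Types} pp \emph{and} ps, \emph{balanced case}. By this we mean
$d_1+d_2=d_3+d_4$ in type pp, and $d_1+d_2$ even in type ps. The sum of
the balanced components of $\CR$ is a ring. It is generated by all the
coefficients of the series of rank one, and by the coefficients of
$a^ib^j$ in $D$ with $i>0$. The series $D(0,b)$ is expressed through
the $y$-blocks. The relations are then the coefficients of
$$P(a)P'(a)-D(a,0).$$
The constant coefficient is the quadratic relation among the monomials
$z^e$, and the others eliminate the redundant generators.

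Give degree $0$ to the generators attached to the $y$-blocks, and
degree $1$ to the others. The derivations preserve the resulting
filtration. The leading forms of the relations are the coefficients of
$PP'$. They form a regular sequence, since the first $m$ of them define
a union of linear spaces of codimension $m$. So they define the graded
ring.

In bidegree $(m,m')$, the dual of the ring generated by the
coefficients of $P$ and $P'$ modulo $PP'=0$ consists of the elements of
$S^m\C[a]\otimes S^{m'}\C[a']$ which vanish when $a_1=a'_1$. This is
the principal ideal generated by $\prod(a_i-a'_j)$. It is isomorphic to
$S^m\C[a]\otimes S^{m'}\C[a']$. The remaining generators contribute
symmetric powers of $\C[b]$ and of $aR$. So \eqref{eq:free} applies.

\emph{Types} pp \emph{and} ps, \emph{general case}. In type pp we may
assume $r=d_1+d_2<d_3+d_4$, and we put $z=z_3$. In type ps we have
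$d_1+d_2=2r+1$, and we put $z=z_1$. Consider the exact sequence
$$0\longrightarrow\CR_{d'}\overset z\longrightarrow\CR_d
\longrightarrow(\CR/z\CR)_d\longrightarrow0.$$
Either $\CR_{d'}=0$, or $d'$ is a smaller size with the same rank $r$.
By induction it is enough to treat the quotient.

In type pp each of its monomials is divisible by $z_4^{d_3+d_4-r}$, and
in type ps by $z_2$. After this division we obtain a component of the
polynomial ring on the coordinates and on the remaining constant terms.
These are $z_1z_4$ and $z_2z_4$ in type pp, and $z_2^2$ in type ps.
Filter by the degree in the mixed coefficients. The duals of the
quotients are of the form \eqref{eq:free}, with $M_j$ among $\C[a]$,
$a\C[a]$, $\C[b]$, $b\C[b]$ and $abR$.
\end{proof}

\subsection{Arbitrary infinitesimal characters}\label{sec:end}

Let $\DD$ be either $I$ or $\DD(G/H)$. In both cases
$\DD=\C[L_1,\dots,L_r]$, where $L_i$ has order $\deg p_i$ and principal
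symbol $p_i$ at the origin. In the first case $L_i=p_i(\partial)$ and
we put $\Omega=\kq$. In the second case we pull $L_i$ back by the
exponential map to $\Omega=\Omega_\delta$. Its coefficients are then
holomorphic on the balanced domain $\{|p_i|<\delta\}$ of $\kq_\C$. In
both cases $L_i$ is the sum of $p_i(\partial)$ and of a series of
homogeneous elements of $\CaD(\kq)^H$ of higher degree.

Let $F\subset\DD$ be an ideal of finite codimension. For each $i$ it
contains a monic polynomial $f_i(L_i)$.

\begin{lemm}\label{lem:monic}
If $\delta$ is small, there is an operator as in lemma \ref{lem:euler}
which kills all the $H$-invariant solutions of $F$, both distributions
on $\Omega$ and formal series.
\end{lemm}

\begin{proof}
In the first case let $\CO$ be $\C[p_1,\dots,p_r]$, acting now by
multiplication. In the second case let it be the ring of convergent
series in the $p_i$. Holomorphic covariants are generated by polynomial
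ones \cite{ROB}. So the $L_i$ belong to the ring $\CO\,\CaD(\kq)^H$.
Let $Q$ be the quotient of this ring by the left ideal generated by $F$
and $(\CaD(\kq)\kh)^H$. It is enough to show that $Q$ is finite over
the noetherian ring $\CO$, since the classes of the $E^j$ then satisfy
a monic relation.

Let $C$ be the ring of $H_\C$-invariant functions on the scheme of
commuting pairs $(w,\xi)$ in $\kq_\C$. For the order filtration,
$\gr Q$ is a quotient of
$$C'=(\CO\otimes_IC)\big/\bigl(\ell_1^{\deg f_1},\dots,\ell_r^{\deg f_r}\bigr),$$
where $\ell_i$ is the principal symbol of $L_i$. By the Kempf--Ness
theorem and \eqref{eq:normal}, a commuting pair with closed orbit
consists of semisimple elements. If all the $p_i(w)$ vanish, then $w=0$
and $\ell_i=p_i(\xi)$. If these also vanish, then $\xi=0$. Hence $C'$
is finite dimensional modulo the $p_i(w)$. Each component of $C'$ of
given degree in $\xi$ is finite over $\CO$. By Nakayama's lemma, graded
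or local, almost all of them vanish.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
The module $\CN$ and its rank $N$ depend only on the representation of
$H$ on $\kq$, and are multiplicative under products. By lemmas
\ref{lem:rank} and \ref{lem:robust} and theorem \ref{thm:chev}, $\CN$
is projective of rank $N$. By lemma \ref{lem:auto}, $\CE$ is then the
sum of $N$ copies of the injective hull of $I/\km$. So the Koszul
complex of the $p_i(\partial)$ on $\CE$ has $H^1=0$, and its $H^0$,
which we call $\CE_0$, has dimension $N$. This complex is graded by the
degree.

Let $\widehat\CE$ be the space of formal series with terms in $\CE$. It
is a $\DD$-module. It contains every $H$-invariant formal solution
$\sum T_a$ of $F$. Indeed, the equation $f_i(L_i)T=0$ expresses
$p_i(\partial)^{\deg f_i}T_a$ through the terms of lower degree, so
$T_a\in\CE$ by induction. Lemmas \ref{lem:euler} and \ref{lem:monic}
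now identify the invariant distribution solutions of $F$ on $\Omega$
with $\operatorname{Hom}_\DD(\DD/F,\widehat\CE)$.

Fix $\lambda\in\C^r$, and consider the Koszul complex of the
$L_i-\lambda_i$ on $\widehat\CE$. In each class of degrees modulo
$\mathbb Z$, the lowest term of a cocycle is a cocycle for the
$p_i(\partial)$. Removing coboundaries one degree at a time, we find
$H^1=0$. The same process shows that each homogeneous element of
$\CE_0$ is the lowest term of an element of $H^0$. Hence $\dim H^0=N$.

It follows that $\operatorname{Hom}_\DD(\,\cdot\,,\widehat\CE)$ is exact
on modules of finite length, and takes each simple module to a space of
dimension $N$. This proves (3), and (1) for distributions.
Hyperfunction solutions on $\kq$ are distributions by \cite{LAU} and
\cite{KAS}.

To prove (2), choose a graded projection $\rho:\CE\to\CE_0$. The map
$T\mapsto\bigl(p\mapsto\rho(p(\partial)T)\bigr)$ is a graded $I$-linear
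map from $\CE$ to $\CE_0\otimes I^\vee$. It is bijective on the socles,
and $\CE$ is injective, so it is an isomorphism. We thus get
homogeneous elements $T_{j,\alpha}$, for $1\le j\le N$ and
$\alpha\in\N^r$. The $T_{j,0}$ form a basis of $\CE_0$, and
$p_i(\partial)$ lowers $\alpha_i$ by one, giving zero if $\alpha_i=0$.

The series $T_j(\lambda)=\sum_\alpha\lambda^\alpha T_{j,\alpha}$ are
$N$ independent formal solutions. By the above, when grouped by degree
they converge to distributions for every $\lambda$. Pair them with a
test function and put $\lambda_i=\mu_i^{\deg p_i}$. We get series of
homogeneous polynomials in $\mu$ which converge everywhere. By Hartogs'
theorem they converge locally uniformly, so $T_j(\lambda)$ is entire.
\end{proof}

We end with two pairs for which the formula is false. In both, $I$ is
generated by a quadratic form $p$. Each level set $\{p=c\}$ with
$c\ne0$ is connected, hence is a single orbit. So $N=2$. We give three
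independent invariant tempered measures on the cone $\{p=0\}$. Their
Fourier transforms are three invariant solutions of $p(\partial)T=0$.

\begin{exem}\label{ex:1}
Let $G=GL_3(\R)$, and let $H$ be the identity component of
$GL_1(\R)\times GL_2(\R)$. We may identify $\kq$ with $\R^2\times\R^2$
so that $H$ acts by $(v,v')\mapsto(gv,gv'/\det g)$ with $\det g>0$, and
$p=\det(v,v')$. The cone has two open orbits, where $v'$ is a positive
or a negative multiple of $v$. Take $\delta_0$ and the restrictions of
the Leray measure $\delta(p)$ to these two orbits.
\end{exem}

\begin{exem}\label{ex:2}
Take the pair $(F_{4(4)},\mathrm{Spin}(5,4))$, of type FII. Then $\kq$
is the spin representation, and $p$ has signature $(8,8)$. The cone
contains the cone of pure spinors, of dimension $11$. The canonical
bundle of the spinor variety is $\CO(-8)$. So this smaller cone carries
an invariant measure which is homogeneous of degree $8$, hence finite
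near $0$. Take this measure, $\delta(p)$ and $\delta_0$.
\end{exem}

\begin{thebibliography}{99}

\bibitem{ARV} W.~Arveson, \emph{Subalgebras of $C^*$-algebras III:
multivariable operator theory}, Acta Math. \textbf{181} (1998).

\bibitem{BLNS} G.~Bellamy, T.~Levasseur, T.~Nevins and J.T.~Stafford,
\emph{Quantum Hamiltonian reduction for polar representations},
arXiv:2109.11467.

\bibitem{BNS} G.~Bellamy, T.~Nevins and J.T.~Stafford, \emph{Invariant
holonomic systems on symmetric spaces and other polar representations},
arXiv:2109.11387.

\bibitem{BER} M.~Berger, \emph{Les espaces sym\'etriques noncompacts},
Ann. Sci. \'Ec. Norm. Sup. \textbf{74} (1957).

\bibitem{CN} T.-H.~Chen and B.C.~Ng\^o, \emph{Invariant theory for the
commuting scheme of symplectic Lie algebras}, arXiv:2102.01849.

\bibitem{VD} G.~van Dijk, \emph{Invariant eigendistributions on the
tangent space of a rank one semisimple symmetric space}, Math. Ann.
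\textbf{268} (1984).

\bibitem{FAR} J.~Faraut, \emph{Distributions sph\'eriques sur les
espaces hyperboliques}, J. Math. Pures Appl. \textbf{58} (1979).

\bibitem{HAR} P.~Harinck, \emph{Regularity of some invariant
distributions on nice symmetric pairs}, arXiv:1407.0934.

\bibitem{HJ} P.~Harinck and N.~Jacquet, \emph{Distributions propres
invariantes sur la paire sym\'etrique
$(\mathfrak{gl}(4,\R),\mathfrak{gl}(2,\R)\times\mathfrak{gl}(2,\R))$},
J. Funct. Anal. \textbf{261} (2011).

\bibitem{HOWE} R.~Howe, \emph{Transcending classical invariant theory},
J. Amer. Math. Soc. \textbf{2} (1989).

\bibitem{KAS} M.~Kashiwara, \emph{The Riemann--Hilbert problem for
holonomic systems}, Publ. RIMS \textbf{20} (1984).

\bibitem{LAU} Y.~Laurent, \emph{Regularity of $\mathcal D$-modules
associated to a symmetric pair}, Ast\'erisque \textbf{284} (2003).

\bibitem{LXY} Y.~Li, J.~Xiao and J.~Yu, \emph{Regularity of complex
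symmetric pairs}, arXiv:2608.18928.

\bibitem{NP} S.~Nadimpalli and S.~Pattanayak, \emph{Quotients of
commuting schemes associated to symmetric pairs}, arXiv:2203.05341.

\bibitem{OM} T.~Oshima and T.~Matsuki, \emph{Orbits on affine symmetric
spaces under the action of the isotropy subgroups}, J. Math. Soc. Japan
\textbf{32} (1980).

\bibitem{PAN} D.~Panyushev, \emph{Commuting involutions of Lie
algebras, commuting varieties, and simple Jordan algebras},
arXiv:1210.3785.

\bibitem{PRO} C.~Procesi, \emph{The invariant theory of $n\times n$
matrices}, Adv. Math. \textbf{19} (1976).

\bibitem{RS} R.W.~Richardson and P.~Slodowy, \emph{Minimum vectors for
real reductive algebraic groups}, J. London Math. Soc. \textbf{42}
(1990).

\bibitem{ROB} M.~Roberts, \emph{A note on coherent $G$-sheaves}, Math.
Ann. \textbf{275} (1986).

\bibitem{ROS} W.~Rossmann, \emph{Nilpotent orbital integrals in a real
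semisimple Lie algebra and representations of Weyl groups}, Progress in
Math., vol.~92, Birkh\"auser, 1990.

\bibitem{SEE} R.~Seeley, \emph{Eigenfunction expansions of analytic
functions}, Proc. Amer. Math. Soc. \textbf{21} (1969).

\bibitem{SEKI} J.~Sekiguchi, \emph{Invariant spherical hyperfunctions
on the tangent space of a symmetric space}, Adv. Stud. Pure Math.
\textbf{6} (1985).

\bibitem{SXX} L.~Song, X.~Xia and J.~Xu, \emph{A higher-dimensional
Chevalley restriction theorem for orthogonal groups}, arXiv:2207.03147.

\end{thebibliography}
\end{document}
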